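\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Gr}{\mathsf{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sac}{\Sigma_{\mathrm{ac}}}
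\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gaussian eigenvector statistics for sparse random graphs]{Entropy and Gaussian Eigenvector Statistics for Sparse Erd\H{o}s--R\'enyi Graphs and the Anderson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that eigenvectors of the Erd\H{o}s--R\'enyi graph of fixed mean degree
are locally Gaussian at almost every energy in the absolutely continuous
spectrum of the limiting Galton--Watson tree. The result holds simultaneously
for all approximate eigenvectors. Conditionally on the tree, every local limit
is a centered Gaussian field whose covariance is a constant multiple of the
imaginary part of the Green function. The same is true for the Anderson model on
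random regular graphs and on random graphs with prescribed degrees. This extends
the theorem of Backhausz and Szegedy from regular graphs to random environments.
As in their theorem, the constant is not determined and may vanish. The proof
needs no local law, no moment bound on the Green function at real energies, and
no prior knowledge of the covariance.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $\Gr_n$ be a random simple graph on $\{1,\ldots,n\}$, with degrees $d_x$ and
real potentials $V_x$, and put
\begin{equation}
\label{eq:operator}
    (H_n\psi)(x):=\sum_{y\sim x}\psi(y)+V_x\psi(x).
\end{equation}
We have two examples in mind. The first is the Erd\H{o}s--R\'enyi graph with
edge probability $c/n$, where $c>1$ is fixed and $V=0$. The second is the
Anderson model, with bounded i.i.d.\ potentials, on a random regular graph of
fixed degree at least three. Both satisfy the following standing assumptions,
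in which $\pi$ is a probability law on $\{0,1,2,\ldots\}$ with
$\sum_kk(k-2)\pi_k>0$ and $\kappa$ is a probability law on an interval $[-K,K]$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} One has $|V_x|\leq K$, and the empirical distribution of the
pairs $(d_x,V_x)$ converges in probability to $\pi\otimes\kappa$.
\item\label{A2} There are $a,C_0>0$ such that $n^{-1}\sum_xe^{ad_x}\leq C_0$
with probability tending to one.
\item\label{A3} Given all the pairs $(d_x,V_x)$, the graph $\Gr_n$ is uniform
among the simple graphs with these degrees.
\end{enumerate}

The local limit of $\Gr_n$ is the unimodular Galton--Watson tree $(T,o)$ with
degree law $\pi$, carrying i.i.d.\ potentials of law $\kappa$. Let $H$ be the
operator \eqref{eq:operator} on $T$, and write
$G(x,y;z):=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$. Define
\[
    \Sac:=\bigl\{E\in\bR:\ \Pp\bigl(0<\Im G(o,o;E+i0)<\infty\bigr)>0\bigr\},
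    \qquad
    \varrho(E):=\E\Im G(o,o;E+i0).
\]
For almost every $E\in\Sac$ one has $0<\varrho(E)<\infty$. For such $E$ and
$\sigma\geq0$, the \emph{Gaussian wave} $\cW_{E,\sigma}$ is the law of the marked
rooted tree $(T,o,X)$ in which, given $T$, the field $X$ is centered Gaussian
with
\begin{equation}
\label{eq:wave}
    \E[X_xX_y\mid T]=\frac{\sigma^2}{\varrho(E)}\,\Im G(x,y;E+i0).
\end{equation}
Here and below $T$ includes its potentials. The field $X$ solves $HX=EX$
pointwise, and $\E X_o^2=\sigma^2$.

For $\psi\in\bR^n$, let $U(\Gr_n,\psi)$ be the law of $\Gr_n$, marked by $V$ and
$\psi$ and rooted at a uniformly chosen vertex. Fix a metric $\dist$ for local
weak convergence of such laws. The problem considered here is whether
$U(\Gr_n,\psi)$ must be close to a Gaussian wave when $\psi$ is an eigenvector
with $\|\psi\|^2=n$.

This is the graph form of Berry's random wave conjecture \cite{Ber77}. For
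random regular graphs without potential it was proposed by Elon \cite{Elo08}.
For sparse random matrices, and for the Anderson model on random regular graphs,
non-rigorous supersymmetric calculations describe eigenvectors in the
delocalized phase as Gaussian amplitudes modulated by the local density of
states; see \cite{FM91,TM19}.

Backhausz and Szegedy \cite{BS19} settled the regular case with $V=0$. They
showed that every approximate eigenvector of a random regular graph is close to
a Gaussian wave with some variance $\sigma^2\in[0,1]$. On the regular tree the
eigenvalue equation and the automorphism group determine the covariance in
advance, and their proof relies on this symmetry. Dembo and McKenzie
\cite{DM26} extended the method to trees of finite cone type, for processes
whose covariance is the one given by the Green function. Local laws provide a
second approach. They give Gaussian eigenvector statistics when the degree grows
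like a power of $n$ \cite{BHY17}, and for edge eigenvectors of random regular
graphs of fixed degree \cite{HHY25}.

None of these results covers our two examples. Their limiting trees have
uncountably many cone types, and the covariance of an eigenvector process is an
unknown function of the environment. Moreover, the Green function at real
energies is not explicit and need not be bounded. What is known is that $\Sac$
can be large. For the Poisson tree, Arras and Bordenave \cite{AB23} proved that
it contains a proportion of $[-2\sqrt c,2\sqrt c]$ that tends to one as
$c\to\infty$. For the Anderson model on the $d$-regular tree, Klein \cite{Kle98}
proved that it contains, up to a null set, any given compact subinterval of
$(-2\sqrt{d-1},2\sqrt{d-1})$ once the disorder is weak enough. Under moment
bounds on the Green function, and for bounded degrees, Anantharaman and Sabri
\cite{AS19} deduced quantum ergodicity from absolute continuity. That statement
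concerns quadratic observables averaged over eigenvectors, and does not identify
the law of an eigenvector.

\subsection{Main results}

\begin{maintheorem}[Approximate eigenvectors are Gaussian waves]
\label{thm:main}
Assume \ref{A1}--\ref{A3}. There is a set $\cE\subset\Sac$, depending only on
$\pi$ and $\kappa$, such that $\Sac\setminus\cE$ is Lebesgue null and the
following holds. For every $E\in\cE$ and $\eps>0$ there is $\delta>0$ such that,
with probability tending to one, every $\psi\in\bR^n$ with
\[
    \|\psi\|^2=n,\qquad \|(H_n-E)\psi\|\leq\delta\|\psi\|
\]
satisfies
\begin{equation}
\label{eq:main}
    \min_{0\leq\sigma\leq1}\dist\bigl(U(\Gr_n,\psi),\cW_{E,\sigma}\bigr)\leq\eps.
\end{equation}
\end{maintheorem}

Since $\delta$ does not depend on $n$, the theorem applies to all eigenvectors
in spectral windows of fixed width.

\begin{corollary}[Eigenvectors]
\label{cor:eigenvectors}
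For every $\eps>0$ there is an open set $O_\eps\supset\cE$ with the following
property. If $J\subset O_\eps$ is compact, then with probability tending to one
every eigenvector $\psi$ of $H_n$ with $\|\psi\|^2=n$ and eigenvalue
$\lambda\in J$ satisfies \eqref{eq:main} for some $E\in\cE$ with
$|E-\lambda|<\eps$.
\end{corollary}

In particular, the only possible limits for the empirical distribution of the
entries of $\psi$ at energy $E\in\cE$ are the laws of
\[
    \sigma\,\bigl(\Im G(o,o;E+i0)/\varrho(E)\bigr)^{1/2}\,Z,
    \qquad 0\leq\sigma\leq1,
\]
where $Z$ is standard normal and independent of $T$. The whole of $\Sac$ is
covered up to a null set. We do not assume large mean degree or weak disorder.

The scope of these statements is limited in three ways. First, exceptional
energies do occur. In the Erd\H{o}s--R\'enyi graph, for example, every vector
supported on the isolated vertices is an eigenvector. Second, nothing is claimed
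outside $\Sac$. Third, as in \cite{BS19}, we do not prove that $\sigma=1$. The
number $1-\sigma^2$ is the share of the $\ell^2$-mass carried by $o(n)$
vertices. Theorem~\ref{thm:main} describes the remaining mass completely, but it
is not a delocalization theorem. If the squared entries are uniformly
integrable, then $\sigma=1$.

\subsection{From entropy to the Gaussian wave}

We follow Backhausz and Szegedy \cite{BS19} in combining a counting inequality
with the addition of Gaussian noise, and in studying the case of equality along
the heat flow. The main change is that the noise is taken at the complex energy
$z=E+i\eta$, with covariance $\Im G(z)$. It is then nondegenerate, all entropies
are integrable, and its entropy per vertex has an exact local formula.
Section~\ref{sec:information} uses this to compare the mutual information
between signal and noisy signal on a ball with that on neighborhoods of edges.

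Section~\ref{sec:real-axis} diagonalizes the noise by a Schur complement. The
resulting coordinates are, up to normalization, the non-backtracking amplitudes
of \cite{AS19}; Green function coordinates are also used in \cite{DM26}. In
these coordinates the information inequality says that a sum of nonnegative
local terms has expectation at most $\eta$. Fatou's lemma then lets us send
$\eta$ to zero on each fixed tree. This is why the almost-everywhere existence
of boundary values can replace all quantitative control of the Green function.

Section~\ref{sec:innovations} splits the wave into orthogonal innovations along
the tree. The vanishing of the local terms makes the corresponding components of
the noisy signal independent, and branching forces them to be Gaussian with a
common variance. This determines the covariance along with the law.
Section~\ref{sec:proofs} returns to finite graphs.

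\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Pairings and the limiting tree}

Number the edges at each vertex $x$ of $\Gr_n$ by \emph{ports} $1,\ldots,d_x$,
uniformly and independently. The numbered graph is a pairing $\fm$ of the
$2m=\sum_xd_x$ half-edges $(x,i)$. By \ref{A3}, this pairing is uniform among
those that produce a simple graph. If $\sum_xd_x^2=O(m)$ and $m\to\infty$, such
pairings form a proportion bounded away from zero of all $(2m-1)!!$ pairings
\cite{Jan09}.

From now on graphs and trees carry ports. A vertex of a rooted tree is then
specified by the sequence of ports leading to it. Put $\bar d:=\sum_kk\pi_k$. In
a \emph{half-tree}, each vertex independently has degree $k$ with probability
$k\pi_k/\bar d$, a potential of law $\kappa$, and a uniformly chosen port
pointing to its parent. At the top vertex this port is left open. The tree $T$
consists of a root $o$ with $(d_o,V_o)\sim\pi\otimes\kappa$, joined to $d_o$
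independent half-trees. The mean number of children in a half-tree exceeds one.
The usual exploration of a uniform pairing shows that the empirical law of
$\Gr_n$ converges in probability to the law of $(T,o)$.

Empirical laws of finite marked graphs, and their limits, are \emph{unimodular}
\cite{AL07}: for every nonnegative function $\varphi$ of a marked graph with two
distinguished vertices,
\begin{equation}
\label{eq:mtp}
    \E\sum_x\varphi(o,x)=\E\sum_x\varphi(x,o).
\end{equation}
Consequently, a property that holds almost surely at the root holds almost
surely at every vertex. The \emph{edge-rooted law} is given by
$\widetilde\E\varphi:=\bar d^{-1}\E\sum_{y\sim o}\varphi(o,y)$. It is invariant
under reversal of the root edge, and under it $T$ consists of two independent
half-trees. If $(T,o,X)$ is unimodular, reversal shows that the conditional law
of $X$ given $T$ does not depend on the position of the root. We write $\E_T$
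for expectation under this conditional law.

For a function $f$ of a rooted marked graph, put
$(\mathbf Af)(o):=\sum_{y\sim o}f(y)$. Under any unimodular law, H\"older's
inequality and \eqref{eq:mtp} give, for $p\geq1$,
\begin{equation}
\label{eq:moments}
    \E|\mathbf Af|^p
    \leq\E\sum_{y\sim o}d_o^{p-1}|f(y)|^p
    \leq\bigl(\E d_o^{2p-1}\bigr)^{1/2}\bigl(\E\, d_o|f|^{2p}\bigr)^{1/2}.
\end{equation}
Thus bounds on all moments of $d_o$ and of $f$ imply bounds on all moments of
$\mathbf A^jf$.

\subsection{The environment seen from the root}

Let $\mathbf H:=\mathbf A+V_o$, acting on functions of $(T,o)$, with domain
$\bigcap_{p<\infty}L^p$. It is symmetric in $L^2$ by \eqref{eq:mtp}.

\begin{lemma}
\label{lem:self-adjoint}
The operator $\mathbf H$ is essentially self-adjoint. Almost surely, $H$ is
essentially self-adjoint on the finitely supported functions on $T$. The
expected spectral measure $\mu$ of $H$ at $o$ has an exponential moment.
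\end{lemma}

\begin{proof}
Simple random walk $(x_i)$ is stationary under the law biased by $d_o$. Hence
H\"older's inequality gives
$\E\mathbf A^j1=\E[d_{x_0}\cdots d_{x_{j-1}}]\leq\E d_o^j$. By \ref{A2},
$\|\mathbf A^j1\|_2^2=\E\mathbf A^{2j}1\leq C_0a^{-2j}(2j)!$. Therefore
$w_j:=(\mathbf A+K)^j1$ satisfies $\|w_j\|_2\leq C^{j+1}j!$. Now
$|\mathbf H^jf|\leq\|f\|_\infty w_j$ and $\|H^j\delta_o\|\leq w_j$. So bounded
functions are analytic vectors for $\mathbf H$, and almost surely every
$\delta_x$ is an analytic vector for $H$. Nelson's theorem \cite{Nel59} gives
the first two claims. The third follows from
$\int\lambda^{2j}\,d\mu\leq\|w_j\|_2^2$.
\end{proof}

The next lemma is the standard ergodicity of $T$ on the event of survival. We
include a proof because our trees carry ports and potentials.

\begin{lemma}
\label{lem:ergodic}
A measurable function $\varphi(T,o)$ that almost surely does not depend on the
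root is almost surely constant on the event that $T$ is infinite.
\end{lemma}

\begin{proof}
We may take $\varphi$ bounded. Let $Z_j$ be the size of the $j$th generation,
and let $\gamma>1$ be the mean number of children in a half-tree. Then
$\gamma^{-j}Z_j\to Z$ in $L^2$, and $Z>0$ almost surely when $T$ is infinite.
Choose a bounded $\varphi'$ that depends on a ball of some radius $k$ and has
$\|\varphi-\varphi'\|_2\leq\eps$. By \eqref{eq:mtp},
\[
    \E\sum_{|x|=j}|\varphi(T,x)-\varphi'(T,x)|
    =\E\bigl[Z_j|\varphi-\varphi'|\bigr]\leq C\eps\gamma^j.
\]
The sum $\sum_{|x|=j}\varphi'(T,x)$ consists of $Z_{j-k}$ i.i.d.\ terms, one for
each half-tree starting in generation $j-k$. After division by $\gamma^j$ it
converges in probability to $c'Z$ for a constant $c'$. Hence
$\E[Z|\varphi-c'|]\leq C\eps$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Green functions on finite subtrees}

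Let $z=E+i\eta$ with $\eta>0$. For $x\sim y$, let $T_{x\to y}$ be the component
of $x$ after removal of the edge $xy$. Let $\zeta_{x\to y}$ be the diagonal
Green function at $x$ of the restriction of $H$ to $T_{x\to y}$. The resolvent
identity gives
\begin{gather}
\label{eq:recursion}
    \frac1{\zeta_{x\to y}}=V_x-z-\sum_{w\sim x,\ w\neq y}\zeta_{w\to x},
    \qquad
    \frac1{G(x,x)}=\frac1{\zeta_{x\to y}}-\zeta_{y\to x},\\
\label{eq:propagation}
    G(x,u)=-\zeta_{x\to y}\,G(y,u),\qquad u\notin T_{x\to y}.
\end{gather}
In particular,
\begin{equation}
\label{eq:apriori}
    (K+|z|+d_x/\eta)^{-1}\leq|\zeta_{x\to y}|,\ |G(x,x)|\leq\eta^{-1}.
\end{equation}

For a finite connected set $A\subset T$ and $x\in A$, define
\[
    \Sigma^A_x:=\sum_{w\sim x,\ w\notin A}\zeta_{w\to x},
    \qquad
    q^A_x:=\eta+\Im\Sigma^A_x,
    \qquad
    M_A:=H|_A-z-\diag(\Sigma^A).
\]
Let $G_A$ be the restriction of $G$ to $A\times A$, and put $C_A:=\Im G_A$ and
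$Q_A:=\diag(q^A)$. The Schur complement formula gives $G_A=M_A^{-1}$. Since
$M_A$ is symmetric and $M_A^*-M_A=2iQ_A$,
\begin{equation}
\label{eq:covariance-factorization}
    C_A=G_AQ_AG_A^*.
\end{equation}
It follows that, for $f\in\bR^A$,
\begin{equation}
\label{eq:amplitudes}
    \langle f,C_A^{-1}f\rangle=\sum_{x\in A}|\alpha^A_x(f)|^2,
    \qquad
    \alpha^A_x(f):=\frac{(M_Af)_x}{\sqrt{q^A_x}}.
\end{equation}

Write $B_r(x)$ for the ball of radius $r$ about $x$. For a fixed $r\geq0$ and
$y\sim o$, we use throughout the sets
\begin{equation}
\label{eq:sets}
    B:=B_{r+1}(o),\qquad D_y:=B_r(o)\cup B_r(y),\qquad F_y:=B\cap T_{y\to o}.
\end{equation}
The sets $F_y$ partition $B\setminus\{o\}$, and $F_y$ is the half of $D_y$ on
the side of $y$. A vertex of $F_y$ has the same neighbors in $B$ as in $D_y$.
Therefore
\begin{equation}
\label{eq:same-rows}
    q^B_x=q^{D_y}_x,\qquad\alpha^B_x=\alpha^{D_y}_x,\qquad x\in F_y.
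\end{equation}
If $\varphi(D,x)$ does not depend on the root, reversal of the root edge gives
\begin{equation}
\label{eq:half}
    \frac12\,\E\sum_{y\sim o}\sum_{x\in D_y}\varphi(D_y,x)
    =\E\sum_{y\sim o}\sum_{x\in F_y}\varphi(D_y,x),
\end{equation}
provided that $\varphi\geq0$ or that the sums are absolutely integrable. For a
function $\Phi(A)$ of the tree and a finite subtree, set
\[
    \Delta\Phi:=\E\Bigl[\Phi(B)-\frac12\sum_{y\sim o}\Phi(D_y)\Bigr].
\]
For example, \eqref{eq:half} gives $\Delta|A|=1$.

\subsection{The set of good energies}

Let $\cE$ be the set of $E\in\Sac$ with the following properties.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} Almost surely, all $\zeta_{x\to y}(E+i\eta)$ and
$G(x,x;E+i\eta)$ have finite nonzero limits as $\eta\downarrow0$. Moreover,
$\varrho(E)<\infty$.
\item\label{E2} Almost surely, $\Im\zeta_{x\to y}(E+i0)>0$ if and only if
$T_{x\to y}$ is infinite.
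\item\label{E3} $E$ is not an eigenvalue of the closure of $\mathbf H$, and
$\kappa$ is not the point mass at $E$.
\end{enumerate}

\begin{lemma}
\label{lem:good-energies}
The set $\Sac\setminus\cE$ is Lebesgue null.
\end{lemma}

\begin{proof}
Herglotz functions have finite boundary values almost everywhere. By Fubini's
theorem, the limits in \ref{E1} exist almost surely for almost every $E$. They
are nonzero because, by \eqref{eq:recursion}, their reciprocals also have finite
limits. The function $\varrho$ is integrable, since spectral measures have mass
one.

At such an energy, \eqref{eq:recursion} gives
$\Im\zeta_{x\to y}=|\zeta_{x\to y}|^2\sum_{w\neq y}\Im\zeta_{w\to x}$. So the
probability that a half-tree has $\Im\zeta=0$ is a fixed point of the offspring
generating function. It is less than one if $E\in\Sac$, and hence equals the
extinction probability. Finite half-trees have $\Im\zeta=0$, so \ref{E2}
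follows. Condition \ref{E3} removes a countable set, by
Lemma~\ref{lem:self-adjoint} and the separability of $L^2$.
\end{proof}

For $E\in\cE$, the identities \eqref{eq:recursion}, \eqref{eq:propagation} and
\eqref{eq:covariance-factorization} remain valid at $\eta=0$, and $M_A$ remains
invertible with inverse $G_A$.

\section{An information inequality for typical processes}
\label{sec:information}

Adapting the terminology of \cite{BS19}, we call a real field $X$ on $T$
\emph{typical} if the following data exist along some sequence $n\to\infty$:
\begin{itemize}
\item deterministic pairs $(d_x,V_x)$ with $|V_x|\leq K$ and
$n^{-1}\sum_xe^{ad_x}\leq C_0$;
\item a set $\cM_n$ of simple pairings with $|\cM_n|\geq e^{-o(n)}(2m-1)!!$;
\item vectors $\psi^\fm\in\bR^n$ with $\|\psi^\fm\|^2\leq n$, such that
$U(\fm,\psi^\fm)$ converges to the law of $(T,o,X)$ uniformly over
$\fm\in\cM_n$.
\end{itemize}
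A typical field is unimodular and has $\E X_o^2\leq1$. Theorem~\ref{thm:main}
will be deduced from the following statement, whose proof occupies this section
and the next two.

\begin{theorem}[Typical eigenvector processes]
\label{thm:rigidity}
Let $E\in\cE$, and let $X$ be typical with $HX=EX$ pointwise almost surely.
Then, for some constant $\sigma\in[0,1]$, the conditional law of $X$ given $T$
is centered Gaussian with covariance \eqref{eq:wave}.
\end{theorem}

In this section $X$ is typical, $\fm$ is uniform on $\cM_n$, and $r\geq0$ and
$\eta>0$ are fixed. We write $\Ent$ for Shannon entropy and $h$ for differential
entropy. A subscript $T$ indicates the entropy of the conditional law given $T$,
viewed as a function of $T$.

\subsection{Counting pairings}

The next lemma is a form of the star--edge entropy inequality; compare
\cite{Bow10,BC15,BS19,BBS22}. We need it conditionally on the whole tree, with
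unbounded degrees and colors.

\begin{lemma}
\label{lem:counting}
Let $c^n\in\bZ^n$ be random, with $\E\|c^n\|^2=O(n)$. Suppose that $U(\fm,c^n)$
converges in probability to the law of $(T,o,c)$. Then $\Ent_T(c_B)$ and
$\sum_{y\sim o}\Ent_T(c_{D_y})$ are integrable, and
\[
    \limsup_{n\to\infty}\frac1n\Ent(c^n\mid\fm)\leq\Delta\Ent_T(c_A).
\]
\end{lemma}

\begin{proof}
Take nested finite partitions of $[-K,K]$ into intervals, with mesh tending to
zero and $\kappa$-null division points. Fix $k\geq r$, and round the potentials
using the $k$th partition. The \emph{type} $t(x)$ of a vertex consists of its
degree and its rounded potential.

Let $\tau(x)$ record the types and ports on the ball of radius $k+1$ about $x$
in the universal cover. Let $L(x)$ record $\tau(x)$ together with the colors on
the ball of radius $r+1$. For a half-edge $e$ from $x$ to $y$, let $\tau'(e)$
record the types and ports on $B_k(x)\cup B_k(y)$ in the cover. Let $\ell(e)$
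record $\tau'(e)$ together with the colors on $B_r(x)\cup B_r(y)$. Then $L(x)$
determines $\ell(e)$ for every half-edge $e$ at $x$, and the label of the
partner of $e$ is the reversal of $\ell(e)$.

Let $N_\ell$ be the number of half-edges with label $\ell$. Given all the
$L(x)$, there are at most $\prod_\ell(N_\ell!)^{1/2}$ compatible pairings. For
labels equal to their own reversal, this uses $(N-1)!!\leq(N!)^{1/2}$. On the
other hand, $\Ent(\fm)\geq\frac12\log(2m)!-o(n)$. With $o_n$ a uniform vertex,
$\Ent((L(x))_x)\leq\sum_x\Ent(L(x))\leq n\Ent(L(o_n)\mid t(o_n))$. The pairs
$(\fm,c^n)$ and $(\fm,(L(x))_x)$ determine each other, so
\begin{equation}
\label{eq:finite-count}
    \Ent(c^n\mid\fm)
    \leq n\Ent\bigl(L(o_n)\mid t(o_n)\bigr)
    -\frac12\,\E\log\frac{(2m)!}{\prod_\ell N_\ell!}+o(n).
\end{equation}

List the data in $L(x)$ in breadth-first order. This gives a prefix code whose
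length $\Lambda$, measured in natural units, is at most
$C\sum_{j\leq k+1}\mathbf A^j\phi$, where $\phi(x):=d_x+\log(2+|c^n_x|)$. By
\eqref{eq:moments}, $\Lambda(L(o_n))$ is bounded in $L^2$. Entropy equals the
expected code length minus the relative entropy with respect to $e^{-\Lambda}$,
and relative entropy is lower semicontinuous. Hence
$\limsup\Ent(L(o_n))\leq\Ent(L)<\infty$, where $L$ is the label of the root of
$(T,o,c)$. By Fatou's lemma, $\liminf\Ent(t(o_n))\geq\Ent(t)$.

The frequencies $N_\ell/2m$ converge in probability to the edge-rooted law of
$\ell$. Merging all but finitely many labels can only decrease the multinomial
coefficient. Stirling's formula and \eqref{eq:finite-count} therefore give
\[
    \limsup\frac1n\Ent(c^n\mid\fm)
    \leq\Ent(L\mid t)-\frac{\bar d}2\,\widetilde\Ent(\ell),
\]
where the tilde refers to the edge-rooted law. In particular,
$\widetilde\Ent(\ell)$ is finite.

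Let $\theta$ be a rounded half-tree cut at depth $k$. The branching structure
of $T$ gives $\Ent(\tau\mid t)=\bar d\Ent(\theta)$ and
$\widetilde\Ent(\tau')=2\Ent(\theta)$. These contributions cancel, and the bound
becomes
\[
    \Ent(c_B\mid\tau)-\frac{\bar d}2\,\widetilde\Ent(c_{D_y}\mid\tau').
\]
As $k\to\infty$, both $\tau$ and $\tau'$ generate the whole tree. The two
conditional entropies are finite, so martingale convergence shows that this
expression tends to $\Delta\Ent_T(c_A)$.
\end{proof}

\subsection{The wave at a complex energy}

Put $g(\lambda):=\sqrt\eta\,|\lambda-z|^{-1}$. Let $\xi$ be an independent field
of i.i.d.\ standard normal variables, and set $W^n:=g(H_n)\xi$ on the finite
graph and $W:=g(H)\xi$ on $T$. Given $T$, the field $W$ is independent of $X$
and has covariance $\Im G(z)$.

\begin{lemma}
\label{lem:noise}
The empirical law of $(\fm,\psi^\fm,W^n)$ converges in probability to the law of
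$(T,o,X,W)$. Moreover,
\begin{equation}
\label{eq:noise-entropy}
    \lim_{n\to\infty}\frac1nh(W^n\mid\fm)=\Delta h_T(W_A).
\end{equation}
\end{lemma}

\begin{proof}
By local convergence and \eqref{eq:moments}, all moments of the empirical
spectral measure $\mu_n$ of $H_n$ converge to those of $\mu$, uniformly on
$\cM_n$. Since $\mu$ has an exponential moment, $\int f\,d\mu_n\to\int f\,d\mu$
for continuous $f$ of polynomial growth, and polynomials are dense in
$L^2(\mu)$.

If $g$ is replaced by a polynomial $p$, the field becomes a local function of
$\xi$. The first claim then follows from Chebyshev's inequality, because only
$o(n^2)$ pairs of vertices are within any fixed distance. The mean square error
per vertex caused by this replacement is $\int(g-p)^2d\mu_n$ on the graph and
$\int(g-p)^2d\mu$ on the tree. This proves the first claim.

The left side of \eqref{eq:noise-entropy} equals
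$\frac12\log(2\pi e\eta)-\int\log|\lambda-z|\,d\mu$. To compute the right side,
write $\zeta_y:=\zeta_{y\to o}$ and $\zeta_y':=\zeta_{o\to y}$. Gaussian
elimination from the leaves gives
\[
    \det M_B=G(o,o)^{-1}\prod_{x\in B\setminus\{o\}}\zeta_{x\to x^-}^{-1},
    \qquad
    \det M_{D_y}=(1-\zeta_y\zeta_y')\prod_{x\in D_y}\zeta_{x\to x^-}^{-1}.
\]
In the first product $x^-$ is the neighbor of $x$ towards $o$. In the second it
is the neighbor towards the opposite half of $D_y$. By
\eqref{eq:covariance-factorization},
\[
    h_T(W_A)=\frac12\sum_{x\in A}\log(2\pi e\,q^A_x)-\log|\det M_A|.
\]
All terms are integrable by \eqref{eq:apriori} and \eqref{eq:moments}. By
\eqref{eq:same-rows} and \eqref{eq:half}, the terms indexed by vertices cancel
in $\Delta h_T(W_A)$, except for the one with $q_o^B=\eta$. Thus
\[
    \Delta h_T(W_A)=\tfrac12\log(2\pi e\eta)+\Re\Psi(z),
    \qquad
    \Psi(z):=\E\Bigl[\log G(o,o)+\frac12\sum_{y\sim o}\log(1-\zeta_y\zeta_y')\Bigr].
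\]
Here $1-\zeta_y\zeta'_y=\zeta'_y/G(o,o)$, and its logarithm is defined as the
difference of two principal logarithms.

It remains to prove the Thouless-type formula
$\Re\Psi(z)=-\int\log|\lambda-z|\,d\mu$; compare \cite{BBGSS24}. By
\eqref{eq:apriori} we may differentiate in $z$ under the expectation. Reversal
of the root edge gives
\[
    \partial_z\Psi
    =\E\Bigl[G(o,o)\Bigl(1+\sum_{y\sim o}\partial_z\zeta_y\Bigr)
      -\sum_{y\sim o}\frac{\zeta'_y\,\partial_z\zeta_y}{1-\zeta_y\zeta_y'}\Bigr]
    =\E G(o,o)=\int\frac{d\mu(\lambda)}{\lambda-z}.
\]
So the two sides of the formula differ by a constant. Both are $-\log t+o(1)$ at
$z=it$ as $t\to\infty$, by dominated convergence.
\end{proof}

\subsection{Mutual information on balls and edges}

Let $I_T(A):=h_T(X_A+W_A)-h_T(W_A)$. This is the mutual information between
$X_A$ and $X_A+W_A$ under the conditional law given $T$.

\begin{proposition}[Information inequality]
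\label{prop:information}
The variables $I_T(B)$ and $\sum_{y\sim o}I_T(D_y)$ are integrable, and
$\Delta I_T\geq0$.
\end{proposition}

\begin{proof}
For $j\geq0$, put $c^n:=\lfloor2^j(\psi^\fm+W^n)\rfloor$ and
$c:=\lfloor2^j(X+W)\rfloor$. Each $X_x+W_x$ has a density, so
Lemma~\ref{lem:noise} shows that Lemma~\ref{lem:counting} applies. By Jensen's
inequality, $\Ent(c^n\mid\fm)\geq h(W^n\mid\fm)+nj\log2$. Since $\Delta|A|=1$,
we obtain
\[
    \Delta h_T(W_A)\leq\Delta\bigl(\Ent_T(c_A)-|A|\,j\log2\bigr).
\]
The expression in parentheses is the differential entropy of the density of
$X_A+W_A$ averaged over dyadic cubes of side $2^{-j}$. It is finite for $j=0$,
and so it decreases to $h_T(X_A+W_A)$ as $j\to\infty$ \cite{Ren59}. It lies
between $h_T(W_A)$ and its value at $j=0$. These bounds are integrable, so
dominated convergence proves the proposition.
\end{proof}

\section{From complex energies to the real axis}
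\label{sec:real-axis}

From now on $E$ and $X$ are as in Theorem~\ref{thm:rigidity}. We display the
dependence on $\eta$ by a superscript. For $\eta=0$, let $W^0$ be, given $T$, a
centered Gaussian field independent of $X$ with covariance $\Im G(E+i0)$. For
$\eta\geq0$ and $s>0$, put $Y:=\sqrt s\,X+W^\eta$. For a complex-valued linear
functional $\alpha$ on $\bR^A$, define the estimation error
\[
    e^\eta_A(\alpha,s):=\E_T\bigl|\alpha(X)-\E_T[\alpha(X)\mid Y_A]\bigr|^2.
\]
It is almost surely finite, because $\E_TX_x^2<\infty$ at every vertex. If
$D\subset B$ and $\alpha$ depends only on the coordinates in $D$, then
\begin{equation}
\label{eq:pythagoras}
    e^\eta_D(\alpha,s)-e^\eta_B(\alpha,s)
    =\E_T\bigl|\E_T[\alpha(X)\mid Y_B]-\E_T[\alpha(X)\mid Y_D]\bigr|^2\geq0.
\end{equation}

\subsection{The defect at a complex energy}

\begin{lemma}
\label{lem:defect}
For $\eta>0$, write $\alpha_x^\eta$ for the functional $\alpha^B_x$ in
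\eqref{eq:amplitudes}. Then
\[
    \E\sum_{y\sim o}\sum_{x\in F_y}\int_0^1
    \bigl(e^\eta_{D_y}(\alpha^\eta_x,s)-e^\eta_B(\alpha^\eta_x,s)\bigr)\,ds\leq\eta.
\]
\end{lemma}

\begin{proof}
Let $S$ be a square-integrable random vector in a Euclidean space, and let $Z$
be an independent standard normal vector. The formula of Guo, Shamai and Verd\'u
\cite{GSV05} states that
\[
    I(S;S+Z)=\frac12\int_0^1\E\bigl\|S-\E[S\mid\sqrt s\,S+Z]\bigr\|^2\,ds.
\]
Apply it, given $T$, to $X_A$ with the Euclidean structure
\eqref{eq:amplitudes}. This gives
\[
    2I_T(A)=\sum_{x\in A}\int_0^1e^\eta_A(\alpha^A_x,s)\,ds.
\]
All summands are nonnegative. By \eqref{eq:same-rows}, \eqref{eq:half} and
Proposition~\ref{prop:information}, the expectation in the lemma equals
\[
    \E\int_0^1e^\eta_B(\alpha^\eta_o,s)\,ds-2\Delta I_T
    \leq\E|\alpha^\eta_o(X)|^2.
\]
Every neighbor of $o$ lies in $B$. Hence $q^B_o=\eta$ and
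$(M_BX)_o=((H-z)X)_o=-i\eta X_o$. Thus $|\alpha_o^\eta(X)|^2=\eta X_o^2$.
\end{proof}

\subsection{Continuity on a fixed tree}

Fix a tree on which the almost sure statements in \ref{E1} and \ref{E2} hold.
Quantities without a superscript $\eta$ now refer to $\eta=0$.

\begin{lemma}
\label{lem:continuity}
Let $A\subset T$ be finite and connected. Then
\begin{equation}
\label{eq:range}
    \ran C_A=\{f\in\bR^A:\ (M_Af)_x=0\text{ whenever }q_x^A=0\}.
\end{equation}
This space has dimension $\#\{x\in A:q^A_x>0\}$ and contains $X_A$. Moreover,
if $\alpha^\eta\to\alpha$ as $\eta\downarrow0$, then
$e^\eta_A(\alpha^\eta,s)\to e_A^0(\alpha,s)$ for every $s>0$.
\end{lemma}

\begin{proof}
The description of the range and its dimension follow from
\eqref{eq:covariance-factorization}, since $C_A$ is real and $G_A=M_A^{-1}$.

If $T_{w\to x}$ is finite, the equation $HX=EX$ and induction from the leaves
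give $X_w=-\zeta_{w\to x}X_x$. If $q^A_x=0$, then by \ref{E2} this applies to
every neighbor $w\notin A$ of $x$. Hence $(M_AX)_x=((H-E)X)_x=0$, and
$X_A\in\ran C_A$.

Let $f=C_Aw\in\ran C_A$ with $w$ real. If $q^A_x=0$, then $\Sigma^A_x$ is a
rational function of $z$ that is regular at $E$. So $(M^\eta_Af)_x=O(\eta)$,
while $q^{A,\eta}_x\geq\eta$. Such vertices contribute $O(\eta)$ to
\eqref{eq:amplitudes}. Since $M_Af=Q_AG_A^*w$, it follows that
\begin{equation}
\label{eq:form-limit}
    \langle f,(C^\eta_A)^{-1}f\rangle\longrightarrow
    \sum_{x:\,q^A_x>0}\frac{|(M_Af)_x|^2}{q_x^A}=\langle w,C_Aw\rangle.
\end{equation}
The limit is the positive definite form on $\ran C_A$ for which $W^0_A$ is
standard normal.

Project $\sqrt s\,X_A+W_A^\eta$ onto $\ran C_A$, orthogonally for the form
$(C_A^\eta)^{-1}$. The discarded component is independent of the pair formed by
$X$ and the projection, so no conditional expectation of $X$ changes. The
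projection is $\sqrt s\,X_A+N^\eta$, where $N^\eta$ is standard normal on
$\ran C_A$ for the form on the left of \eqref{eq:form-limit}. Hence the joint
law of $X_A$ and the projection converges in total variation to that of
$(X_A,\sqrt s\,X_A+W^0_A)$. This implies convergence of the minimal mean square
error for every bounded function of $X_A$. The square root of that error is
$1$-Lipschitz in the $L^2$-norm of the function being estimated. Truncation
completes the proof.
\end{proof}

\begin{proposition}[Locality of conditional means]
\label{prop:locality}
There is $s>0$ such that the following holds almost surely for
$Y=\sqrt s\,X+W^0$. For every choice of the vertex $o$ and the radius $r$ in
\eqref{eq:sets}, and every $y\sim o$ with $T_{y\to o}$ infinite,
\begin{equation}
\label{eq:locality}
    \E_T[X_u\mid Y_B]=\E_T[X_u\mid Y_{D_y}],\qquad u\in F_y\cup\{o\}.
\end{equation}
\end{proposition}

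\begin{proof}
The integrands in Lemma~\ref{lem:defect} are nonnegative by
\eqref{eq:pythagoras}. If $q^B_x>0$, then $\alpha^\eta_x$ converges as
$\eta\downarrow0$. Fatou's lemma and Lemma~\ref{lem:continuity} show that, for
almost every $s\in(0,1)$ and almost every tree,
\[
    \E_T[(M_BX)_x\mid Y_B]=\E_T[(M_BX)_x\mid Y_{D_y}]
\]
for all such $x\in F_y$. The same identity holds when $q^B_x=0$, since then
$(M_BX)_x=0$. Choose one $s$ that works for every $r$. By unimodularity the
identities hold with any vertex in place of $o$.

It remains to check that each evaluation $f\mapsto f_u$, $u\in F_y\cup\{o\}$, is
a real linear combination of the real and imaginary parts of the functionals
$(M_Bf)_x$, $x\in F_y$. Suppose that these all vanish at a real vector $f$.
Elimination from the leaves gives $f_x=-\zeta_{x\to x^-}f_{x^-}$ for $x\in F_y$,
where $x^-$ is the neighbor of $x$ towards $o$. In particular,
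$f_y=-\zeta_{y\to o}f_o$. As $\Im\zeta_{y\to o}>0$, this forces $f_o=0$. Hence
$f$ vanishes on $F_y\cup\{o\}$, which proves the claim.
\end{proof}

\section{Innovations and Gaussianity}
\label{sec:innovations}

\subsection{The geometry of the wave}

Fix $s$ as in Proposition~\ref{prop:locality}, and fix an infinite tree on which
all the preceding almost sure statements hold. Choose vectors $k_x$ in a real
Hilbert space with $\langle k_x,k_y\rangle=\Im G(x,y;E+i0)$. Let $\cK_A$ be the
span of $\{k_x:x\in A\}$, and let $b(x)$ be the number of neighbors $w$ of $x$
with $T_{w\to x}$ infinite. Applied to stars and edges,
Lemma~\ref{lem:continuity} gives
\begin{equation}
\label{eq:relations}
    \sum_{w\sim x}k_w=(E-V_x)k_x,
    \qquad
    k_w=-\zeta_{w\to x}k_x\ \text{ if $T_{w\to x}$ is finite},
    \qquad
    \dim\cK_{B_1(x)}=b(x).
\end{equation}
A \emph{core edge} is an edge whose removal leaves two infinite components. The
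core edges form a connected subgraph, and $\dim\cK_{\{x,y\}}=2$ for each of
them.

The next lemma is the Markov property of the wave across an edge.

\begin{lemma}
\label{lem:markov}
Let $y\sim o$ and $u\in T_{y\to o}$. The component of $k_u$ orthogonal to
$\cK_{\{o,y\}}$ is orthogonal to $k_{u'}$ for every $u'\in T_{o\to y}$.
\end{lemma}

\begin{proof}
If $T_{y\to o}$ is finite, this component is zero by \eqref{eq:relations}.
Otherwise, \eqref{eq:propagation} gives $G(u,u')=\rho\,G(o,u')$ for all
$u'\in T_{o\to y}$, with $\rho\in\bC$ independent of $u'$. Since
$\zeta_{y\to o}\notin\bR$, we can write $\rho=a_1-a_2\zeta_{y\to o}$ with real
$a_1,a_2$. Then $G(u,u')=a_1G(o,u')+a_2G(y,u')$. Taking imaginary parts shows
that $k_u-a_1k_o-a_2k_y$ is orthogonal to all these $k_{u'}$. By the first
relation in \eqref{eq:relations} at $o$, it is also orthogonal to $k_y$. It is
therefore the component in question.
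\end{proof}

For finite connected $A$, we have $Y_A\in\ran C_A$ by
Lemma~\ref{lem:continuity}. We may thus identify $Y_A$ with the unique vector of
$\cK_A$ such that $\langle Y_A,k_x\rangle=Y_x$ for $x\in A$. We do the same for
$X_A$ and $W^0_A$. Restriction to a subset becomes orthogonal projection, and
$W^0_A$ becomes standard normal. Hence $Y_A$ has a smooth positive density $f_A$
on $\cK_A$, and differentiation under the integral gives
\[
    \nabla\log f_A(Y_A)=\sqrt s\,\E_T[X_A\mid Y_A]-Y_A.
\]
By \eqref{eq:locality}, the derivative of $\log f_B$ in the direction $k_u$
depends only on the projection to $\cK_{D_y}$. So, whenever $T_{y\to o}$ is
infinite,
\begin{equation}
\label{eq:hessian}
    \nabla^2\log f_B\,(v,w)\equiv0,
    \qquad v\in\cK_{F_y\cup\{o\}},\quad w\in\cK_B\ominus\cK_{D_y}.
\end{equation}
For $\lambda>0$, call $A$ \emph{$\lambda$-normal} if $Y_A$ is Gaussian with
covariance $\lambda^{-1}\mathrm{Id}$ on $\cK_A$ and any mean. Equivalently,
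$-\nabla^2\log f_A\equiv\lambda\,\mathrm{Id}$.

\subsection{Branching vertices}

\begin{lemma}
\label{lem:branching}
Let $b(o)\geq3$, and put $S:=B_1(o)$ and $R:=\cK_S\ominus\bR k_o$. The
components of $Y_S$ in $\bR k_o$ and in $R$ are independent. The second is
Gaussian, with covariance a multiple of the identity.
\end{lemma}

\begin{proof}
Let $y_1,\ldots,y_b$ be the neighbors of $o$ with infinite branches, and let
$\rho_i$ be the projection of $k_{y_i}$ to $R$. Put $\zeta_i:=\zeta_{y_i\to o}$
and $g_o:=G(o,o)$. Then $\|k_o\|^2=\Im g_o=|g_o|^2\sum_i\Im\zeta_i>0$. By
\eqref{eq:relations}, the $\rho_i$ span the $(b-1)$-dimensional space $R$ and sum
to zero. Since $b\geq3$, any two of them are linearly independent. For $i\neq
j$, \eqref{eq:propagation} gives
\begin{equation}
\label{eq:nonorthogonal}
    \langle \rho_i,\rho_j\rangle
    =\Im(g_o\zeta_i\zeta_j)-\frac{\Im(g_o\zeta_i)\Im(g_o\zeta_j)}{\Im g_o}
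    =-\frac{|g_o|^2\Im\zeta_i\Im\zeta_j}{\Im g_o}\neq0.
\end{equation}

By \eqref{eq:hessian} with $r=0$, the symmetric operator $\nabla^2\log f_S$
preserves, at every point, each plane spanned by $k_o$ and $\rho_i$. It therefore
preserves their intersection $\bR k_o$, and hence each line $\bR \rho_i$. By
\eqref{eq:nonorthogonal}, the eigenvalues on the lines $\bR\rho_i$ coincide. Thus
$\log f_S$ is the sum of a function on $\bR k_o$ and a function $\chi$ on $R$,
and $\nabla^2\chi=\beta\,\mathrm{Id}$ for a scalar function $\beta$. In
orthonormal coordinates on $R$, one has
$\partial_j\beta=\partial_i(\partial_i\partial_j\chi)=0$ for $i\neq j$. As
$\dim R\geq2$, the function $\beta$ is constant.
\end{proof}

To determine the remaining component we use two neighboring stars.

\begin{lemma}
\label{lem:seed}
Almost every infinite tree contains adjacent vertices $o,y$ with
$b(o),b(y)\geq3$ and $\langle k_o,k_y\rangle\neq0$.
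\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ergodic}, it suffices to show that the root edge has this
property with positive probability under the edge-rooted law. Choose $j\geq2$
with $\pi_{j+1}>0$. Let $\Omega$ be the event that the top vertex of a half-tree
has exactly $j$ children, all with infinitely many descendants. Condition both
half-trees at the root edge on $\Omega$. Then $b(o)=b(y)=j+1$, and
$\zeta:=\zeta_{y\to o}$ and $\zeta':=\zeta_{o\to y}$ are i.i.d.\ in the open
upper half-plane.

We have $G(o,y)=-\zeta\zeta'/(1-\zeta\zeta')$. If its imaginary part vanished
almost surely, then $\arg\zeta+\arg\zeta'$ would almost surely equal a straight
angle. By independence, $\zeta$ would be purely imaginary on $\Omega$. By
\eqref{eq:recursion},
\[
    V-E-\Re\zeta_1-\cdots-\Re\zeta_j=0\qquad\text{almost surely}.
\]
Here the variables are independent, $V\sim\kappa$, and each $\zeta_i$ is the
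Green function of a half-tree conditioned to be infinite. So $V$ and
$\Re\zeta_i$ are constant. The latter constant is zero, because $\Omega$ has
positive probability and is contained in the event of survival. Hence $V=E$
almost surely, contrary to \ref{E3}.
\end{proof}

\begin{lemma}
\label{lem:stars}
For almost every infinite tree there is $\lambda>0$ such that every star
$B_1(x)$ is $\lambda$-normal.
\end{lemma}

\begin{proof}
Take $o,y$ as in Lemma~\ref{lem:seed}. By Lemma~\ref{lem:branching} at $o$ and at
$y$, both $k_o$ and $k_y$ are eigenvectors of $\nabla^2\log f_{\{o,y\}}$ at
every point. They span the plane $\cK_{\{o,y\}}$ and are not orthogonal, so this
Hessian is scalar. Its eigenvalue in the direction orthogonal to $k_o$ is
constant, again by Lemma~\ref{lem:branching}. Thus $\{o,y\}$ is $\lambda$-normal
for some $\lambda>0$.

Suppose that a core edge $\{x,w\}$ is $\lambda$-normal. If $b(x)=2$, then
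$\cK_{B_1(x)}=\cK_{\{x,w\}}$ by dimension, so $B_1(x)$ is $\lambda$-normal. If
$b(x)\geq3$, the plane $\cK_{\{x,w\}}$ contains $k_x$ and a nonzero vector
orthogonal to it. The edge therefore fixes both the law of the first component
in Lemma~\ref{lem:branching} and the variance of the second. Again $B_1(x)$ is
$\lambda$-normal. Since the core is connected, this proves the claim at all its
vertices.

Any other vertex lies in a finite branch attached to a core vertex $x$. By
\eqref{eq:relations}, the space of its star is $\bR k_x$, and the claim follows
by projection.
\end{proof}

\subsection{From stars to balls}

\begin{proposition}
\label{prop:balls}
With $\lambda$ as in Lemma~\ref{lem:stars}, every ball of $T$ is
$\lambda$-normal.
\end{proposition}

\begin{proof}
Assume that all balls of radius $r\geq1$ are $\lambda$-normal, and let
$B=B_{r+1}(o)$. Note that $F_y\cup\{o\}\subset B_r(y)$ for $y\sim o$. If $o$ has
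only one infinite branch, through $y$, then $\cK_B=\cK_{F_y\cup\{o\}}$ by
\eqref{eq:relations}, and there is nothing to prove. Assume that $b(o)\geq2$.

For $y\sim o$, define
\[
    N_y:=\cK_{F_y\cup\{o\}}\ominus\cK_{\{o,y\}},
    \qquad
    N'_y:=\cK_{(F_y\cap B_r(o))\cup\{o\}}\ominus\cK_{\{o,y\}},
    \qquad
    L_y:=N_y\ominus N_y'.
\]
The space $L_y$ holds the innovations of the last generation in the branch
through $y$. It is zero if that branch is finite. By Lemma~\ref{lem:markov},
\[
    \cK_B=\cK_{B_1(o)}\oplus\bigoplus_{y\sim o}N_y
         =\cK_{B_r(o)}\oplus\bigoplus_{y\sim o}L_y,
    \qquad
    \cK_{D_y}=\cK_{B_r(o)}\oplus L_y.
\]

Fix an infinite branch $y$. As $y'$ runs over the other infinite branches, the
spaces $\cK_{F_{y'}\cup\{o\}}$ span $\cK_B\ominus N_y$, by \eqref{eq:relations}.
Also $L_y\perp\cK_{D_{y'}}$ for each such $y'$. By \eqref{eq:hessian}, the mixed
derivatives of $\log f_B$ between $\cK_B\ominus N_y$ and $L_y$ vanish. Hence the
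components of $Y_B$ in these two spaces are conditionally independent given its
component in $N'_y$.

Since $N_y\subset\cK_{B_r(y)}$, the induction hypothesis shows that the
component in $L_y$ is Gaussian with covariance $\lambda^{-1}\mathrm{Id}$ and is
independent of the component in $N'_y$. It is therefore independent of the whole
component in $\cK_B\ominus L_y$. This holds for every $y$, and $B_r(o)$ is
$\lambda$-normal. Thus $B$ is $\lambda$-normal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
If $T$ is finite, then $\Im G(E+i0)=0$, and $X=0$ by
Lemma~\ref{lem:continuity} with $A=T$. Suppose that $T$ is infinite. By
Proposition~\ref{prop:balls}, the field $\sqrt s\,X+W^0$ is conditionally
Gaussian with covariance $\lambda^{-1}\Im G(E+i0)$. Dividing characteristic
functions shows that $X$ is conditionally Gaussian with covariance
$\beta\Im G(E+i0)$, where $\beta=(\lambda^{-1}-1)/s\geq0$. The number $\beta$
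does not depend on the root, so it is deterministic by Lemma~\ref{lem:ergodic}.

The conditional mean $\bar X(T,o):=\E_TX_o$ lies in $L^2$ and satisfies
$(\mathbf A+V_o)\bar X=E\bar X$ pointwise. For $f$ in the domain of $\mathbf H$,
the product $|\bar X|\,\mathbf A|f|$ is integrable by \eqref{eq:moments}. So
\eqref{eq:mtp} gives $\langle\mathbf Hf,\bar X\rangle=E\langle f,\bar X\rangle$.
Thus $\bar X\in\ker(\mathbf H^*-E)$, which is trivial by
Lemma~\ref{lem:self-adjoint} and \ref{E3}. Finally,
$\sigma^2:=\beta\varrho(E)=\E X_o^2\leq1$.
\end{proof}

\section{Consequences for finite graphs}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\cE$ has full measure in $\Sac$ by Lemma~\ref{lem:good-energies}. We
work with laws of graphs carrying ports. Forgetting the ports is continuous.

Let $\mathcal N$ be the set of unimodular laws of $(T,o,X)$ with the given law
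of $T$ and with $\E X_o^2\leq1$. Under any unimodular law with $\E X_o^2\leq1$,
\eqref{eq:mtp} gives
\[
    \Pp\Bigl(\max_{x\in B_r(o)}|X_x|>t,\ |B_{2r}(o)|\leq N\Bigr)\leq N/t^2.
\]
So such laws are tight whenever their graph marginals are tight. It follows that
$\mathcal N$ is compact. It also follows that the distance from $U(\Gr_n,\psi)$
to $\mathcal N$ tends to zero in probability, uniformly over $\|\psi\|^2=n$.

Suppose that the theorem fails for some $E\in\cE$ and $\eps>0$. Then for each
$j$ there are $p_j>0$ and infinitely many $n$ with the following property. With
probability at least $2p_j$, some $\psi$ with $\|\psi\|^2=n$ and
$\|(H_n-E)\psi\|\leq\|\psi\|/j$ violates \eqref{eq:main}. Choose a finite
$1/j$-net of $\mathcal N$, of cardinality $N_j$. Take such an $n=n_j\geq j$ so
large that $p_j/N_j\geq e^{-\sqrt n}$ and that, outside an event of probability
$p_j$, the bound in \ref{A2} holds and every $U(\Gr_n,\psi)$ is within $1/j$ of
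$\mathcal N$.

By the pigeonhole principle, we can fix a net point $\nu_j$ and values
$(d_x,V_x)$ satisfying the bound in \ref{A2} with the following property. With
conditional probability at least $e^{-\sqrt n}$, there is a violating vector
whose empirical law is within $2/j$ of $\nu_j$. Let $\cM_n$ be the corresponding
set of pairings, and choose such a vector $\psi^\fm$ for each $\fm\in\cM_n$.
Simple pairings form a proportion bounded below of all pairings, so
$|\cM_n|\geq e^{-o(n)}(2m-1)!!$.

Pass to a subsequence along which $\nu_j\to\nu$. Then $\nu$ is the law of a
typical field $X$. The quantity $((H-E)X)_o$ is a continuous function of the
marked rooted graph, and its mean square under $U(\fm,\psi^\fm)$ is at most
$j^{-2}$. Hence $HX=EX$ almost surely under $\nu$. By
Theorem~\ref{thm:rigidity}, $\nu$ becomes $\cW_{E,\sigma}$ for some
$\sigma\in[0,1]$ when the ports are forgotten. For large $j$ this contradicts
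the choice of the vectors $\psi^\fm$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigenvectors}]
For $E\in\cE$, let $\delta_E\leq\eps$ be given by Theorem~\ref{thm:main}. Let
$O_\eps$ be the union of the intervals $(E-\delta_E,E+\delta_E)$. A compact set
$J\subset O_\eps$ is covered by finitely many of them. An eigenvector with
eigenvalue in $(E-\delta_E,E+\delta_E)$ satisfies
$\|(H_n-E)\psi\|\leq\delta_E\|\psi\|$. Apply Theorem~\ref{thm:main} at each of
the finitely many centers.
\end{proof}

\end{document}
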